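\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Fu}{\underline{\mathrm{F}}}
\newcommand{\Eu}{\underline{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\title{Finite models for proper actions of outer\\ automorphism groups of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
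\maketitle

\section{Introduction}

The outer automorphism group of a finitely generated free group acts with finite stabilizers and compact quotient on a contractible complex, the spine of outer space \cite{CV}. Krsti\'c and Vogtmann \cite{KV} showed that every finite subgroup has a contractible fixed set in this complex. Ji and Wolpert \cite{JW} and Mislin \cite{Mis} found complexes with the same properties for mapping class groups of surfaces. In general, a $\Gamma$-CW complex with finite stabilizers in which every finite subgroup has a contractible fixed set is a model for $\Eu\Gamma$, the classifying space for proper actions. We say that $\Gamma$ is of \emph{type $\Fu$} when some model has compact quotient. A torsionfree group is of type $\Fu$ exactly when it is \emph{geometrically finite}, that is, has a finite $K(\Gamma,1)$-complex.

Free groups and surface groups are the basic examples of hyperbolic groups. We settle the question of whether the same finiteness holds for the outer automorphism group of every hyperbolic group. Our main theorem also allows virtually abelian cusps, but the following case needs no further definitions.

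\bigskip
\noindent{\bf Corollary \ref{hyperbolic}} {\em Let $G$ be a hyperbolic group, possibly with torsion. Then $\Out(G)$ and $\Aut(G)$ are of type $\Fu$.}
\bigskip

\noindent In particular, $\Out(G)$ has finitely many conjugacy classes of finite subgroups, and all of its torsionfree subgroups of finite index are geometrically finite.

For one-ended $G$, the structure of a finite-index subgroup of $\Out(G)$ was determined by Sela \cite{Sela} and Levitt \cite{Lev}; see \cite{HaMa} for recent work on its geometry. Guirardel and Levitt \cite{GLfree,GLMcCool} proved that $\Out(G)$ has a geometrically finite subgroup of finite index when $G$ is torsionfree and hyperbolic, or more generally toral relatively hyperbolic. For hyperbolic groups with torsion, the strongest general finiteness theorem we know is finite presentability, due to Carette \cite{Car}. As far as we know, the corollary is new even for torsionfree $G$. It cannot be read off from a subgroup of finite index: Leary and Nucinkis \cite{LN} constructed finite extensions of geometrically finite groups with infinitely many conjugacy classes of finite subgroups. Moreover, the recent construction of a hyperbolic group that is not residually finite \cite{OAI} implies that $\Out(G)$ need not be virtually torsionfree at all, as we explain at the end of section~\ref{ends}.

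The method comes from the work of Hong and McCullough \cite{HM} on Haken 3-manifolds. They avoid passing to subgroups of finite index by mapping the entire mapping class group, with virtually abelian kernel, onto a finite-index subgroup of a product of wreath products of surface mapping class groups. They then lift a proper cocompact action through the kernel by the Seifert construction of \cite{KLR}. We apply this idea to the canonical splitting of a one-ended group, keeping track of the fixed sets of finite subgroups.

When $G$ has infinitely many ends, the group of twists is no longer virtually abelian. In place of the Euclidean fibers of the Seifert construction we use spaces of equivariant maps, from the edges at a vertex of a tree to a classifying space associated with the vertex group. This leads to theorem~\ref{reduction}, which reduces the problem for a finitely presented group to its one-ended factors. The reduction does not involve hyperbolicity, and it has the following application. Here $\cH(M)=\pi_0(\mathrm{Diff}(M))$.

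\bigskip
\noindent{\bf Theorem \ref{threemanifolds}} {\em For every closed connected orientable 3-manifold $M$, the mapping class group $\cH(M)$ is of type $\Fu$.}
\bigskip

\noindent For Haken $M$, a proper cocompact action on a contractible complex was given in \cite{HM}, without control of fixed sets. For other recent work on finite subgroups of $\cH(M)$, see \cite{BT}.

Section~\ref{jsj} collects the facts about relatively hyperbolic groups that we need, and section~\ref{typeF} gives the closure properties of type $\Fu$, including our form of the Seifert construction. Section~\ref{vertex} treats Fuchsian and virtually abelian groups. These are the pieces from which the one-ended case is assembled in section~\ref{oneend}. In section~\ref{ends} we prove the reduction theorem and the main theorem, and the last section contains the application to 3-manifolds.

\section{The canonical splitting}\label{jsj}

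Let $\cC$ be the class of groups that are hyperbolic relative to a finite family of finitely generated virtually abelian subgroups. The family may be empty, or may consist of the group itself. Thus $\cC$ contains the hyperbolic groups and the toral relatively hyperbolic groups, among them the limit groups. For any group $G$ and any subgroup $K$ of $\Out(G)$, we write $G[K]$ for the preimage of $K$ in $\Aut(G)$.

\begin{proposition}\label{classC}
Let $G\in\cC$.
\begin{enumerate}
\item[\rm(i)] $G$ is finitely presented, and its center $Z(G)$ is finite unless $G$ is virtually abelian.
\item[\rm(ii)] There is a cocompact $G$-CW complex with finitely generated virtually abelian stabilizers, in which every finite subgroup has a contractible fixed set.
\item[\rm(iii)] Every group quasi-isometric to $G$ lies in $\cC$, and $G[K]\in\cC$ when $K$ is finite.
\item[\rm(iv)] The vertex groups of any splitting of $G$ over finite groups lie in $\cC$.
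\end{enumerate}
\end{proposition}

\noindent For (i) see \cite{Osin}, where it is also shown that finite and two-ended peripheral subgroups may be discarded. We always discard them. Part (ii) is the main theorem of \cite{MPP}. The first assertion of (iii) follows from \cite[theorem~4.8]{BDM} and the fact that a group quasi-isometric to $\Z^n$ is virtually $\Z^n$. The second follows because $G[K]$ contains $G/Z(G)$ with finite index. The vertex groups in (iv) are finitely generated and undistorted, so \cite[theorem~1.8]{DS} applies to them.

We call a group $H$ \emph{Fuchsian} if it has a finite normal subgroup $F$ such that $H/F$ is the fundamental group of a compact hyperbolic 2-orbifold with geodesic boundary. The boundary may be empty, and mirrors are allowed. The \emph{boundary subgroups} of $H$ are the stabilizers of the boundary geodesics of the universal cover. They are maximal two-ended subgroups, are their own normalizers, and form finitely many conjugacy classes. We write $\Mod(H)$ for the subgroup of $\Out(H)$ represented by automorphisms that permute the boundary subgroups.

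Suppose that $G$ acts on a tree $T$ with finite quotient. Let $\Gamma$ be a subgroup of $\Out(G)$ such that $G[\Gamma]$ acts on $T$, with conjugation by $g$ acting as $g$. Then $\Gamma$ acts on $T/G$, and we write $\Gamma^0$ for the kernel of this action. For a vertex $v$ of $T$, let $\Gamma_v$ be the stabilizer of its image in $T/G$. Each element of $\Gamma_v$ has a representative fixing $v$, unique up to conjugation by elements of $G_v$. Restriction therefore defines
$$\rho_v\colon\Gamma_v\to\Out(G_v).$$
Let $M_v\subset\Out(G_v)$ consist of the classes of automorphisms whose restriction to each incident edge group is conjugation by some element of $G_v$, which may depend on the edge. Products over $v$ will always be taken over one vertex from each $G$-orbit.

\begin{theorem}[Guirardel and Levitt]\label{GL}
Let $G\in\cC$ be one-ended and not virtually abelian, and let $\Gamma=\Out(G)$. There is a $G$-tree $T$ with finite quotient, possibly a point, on which $\Aut(G)$ acts as above, with the following properties.
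\begin{enumerate}
\item[\rm(a)] The kernel of $\rho=\prod\rho_v\colon\Gamma^0\to\prod\Out(G_v)$ is finitely generated and virtually abelian.
\item[\rm(b)] The image of $\rho$ contains $\prod M_v$ as a subgroup of finite index.
\item[\rm(c)] For each $v$, either $M_v$ is finite, or $G_v$ is finitely generated and virtually abelian, or $G_v$ is Fuchsian. In the last case each incident edge group has finite index in a boundary subgroup, and each boundary subgroup contains an incident edge group.
\end{enumerate}
\end{theorem}

\noindent The tree is the canonical JSJ tree over elementary subgroups, and the theorem collects results from sections 3 and 4 of \cite{GLsplit}. For hyperbolic groups it is due to Bowditch \cite{Bow} and Levitt \cite{Lev}. In \cite{GLsplit} the automorphisms are required to preserve the peripheral structure. That is automatic here, up to a permutation, since the conjugates of the peripheral subgroups are exactly the maximal virtually abelian subgroups of rank at least two. The kernel in (a) is virtually the group of twists, a quotient of a finite product of elementary subgroups of $G$.

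\section{Groups of type $\Fu$}\label{typeF}

A group of type $\Fu$ has finitely many conjugacy classes of finite subgroups, since each finite subgroup fixes a cell. By equivariant simplicial approximation, a cocompact model may be taken to be simplicial, with the stabilizer of each simplex fixing it pointwise. The following standard argument is taken from \cite[proposition~5.1]{LW}.

\begin{lemma}\label{combination}
Let $X$ be a cocompact $\Gamma$-CW complex in which every finite subgroup has a contractible fixed set. If all cell stabilizers are of type $\Fu$, then so is $\Gamma$.
\end{lemma}

\begin{proof}
If $E$ is a model for $\Eu\Gamma$, then so is $X\times E$ with the diagonal action. This product is built by attaching finitely many pieces $\Gamma\times_{\Gamma_\sigma}(D^n\times E)$ along $\Gamma\times_{\Gamma_\sigma}(S^{n-1}\times E)$, one for each orbit of cells $\sigma$ of $X$. As a $\Gamma_\sigma$-space, $E$ is homotopy equivalent to a cocompact model $E_\sigma$ for $\Eu\Gamma_\sigma$. Replace $E$ by $E_\sigma$ in each piece, in order of increasing dimension, and make the attaching maps cellular. By the gluing lemma the equivariant homotopy type is unchanged, and the result is cocompact.
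\end{proof}

\begin{lemma}\label{closure}
\begin{enumerate}
\item[\rm(i)] Finitely generated virtually abelian groups are of type $\Fu$, and so are all groups in $\cC$.
\item[\rm(ii)] Type $\Fu$ passes to subgroups of finite index, to finite direct products, and to wreath products with finite symmetric groups.
\item[\rm(iii)] If $X$ is a cocompact model for $\Eu\Gamma$ and $K\subset\Gamma$ is finite, then the normalizer $N(K)$ acts cocompactly on $X^K$. Both $N(K)$ and $N(K)/K$ are of type $\Fu$.
\end{enumerate}
\end{lemma}

\begin{proof}
A finitely generated virtually abelian group acts properly and cocompactly by isometries on a Euclidean space, and the fixed sets of its finite subgroups are nonempty affine subspaces. The rest of (i) follows from proposition~\ref{classC}(ii) and lemma~\ref{combination}.

In (ii), only wreath products need comment. If $X$ is a cocompact simplicial model for $\Eu\Gamma$, then $\Gamma\wr\Sym(n)$ acts properly and cocompactly on the barycentric subdivision of $X^n$. The fixed set of a finite subgroup is a product of fixed sets in $X$ of finite subgroups of $\Gamma$, one for each orbit of coordinates.

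For (iii), fix a cell $\sigma$. If $\gamma\sigma\subset X^K$, then $\gamma^{-1}K\gamma$ is one of the finitely many subgroups of $\Gamma_\sigma$, and this subgroup determines the coset $N(K)\gamma$. So $X^K/N(K)$ is compact, and $X^K$ is a model for both groups.
\end{proof}

The next proposition is the Seifert construction of \cite[proposition~3.3]{HM}, carried out one cell at a time so that fixed sets remain visible. Its first part is due to L\"uck \cite{Luck}.

\begin{proposition}\label{seifert}
Let $\pi\colon\Gamma\to Q$ be a homomorphism whose image has finite index, and suppose that $Q$ is of type $\Fu$. If the preimage of every finite subgroup of $Q$ is of type $\Fu$, then so is $\Gamma$. This holds in particular when the kernel of $\pi$ is virtually polycyclic.
\end{proposition}

\begin{proof}
Let $\Gamma$ act through $\pi$ on a cocompact model $L$ for $\Eu Q$, and apply lemma~\ref{combination}. This proves the first assertion. If the kernel is finitely generated and virtually abelian, then so are the preimages of finite subgroups, and the complex obtained has a Euclidean fiber over each cell of $L$. An infinite virtually polycyclic group has an infinite finitely generated abelian normal subgroup. By the case just proved and induction on Hirsch length, every virtually polycyclic group is of type $\Fu$. The last assertion follows.
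\end{proof}

We can now deal with groups that permute the pieces of a decomposition.

\begin{lemma}\label{permute}
Let $\Gamma$ act on a finite set $I$ with stabilizers $\Gamma_i$. Let $N_i$ be normal in $\Gamma_i$, with $\gamma N_i\gamma^{-1}=N_{\gamma i}$, and suppose that each $Q_i=\Gamma_i/N_i$ is of type $\Fu$. Let $\Gamma^0$ be a subgroup of finite index acting trivially on $I$. If $\Gamma^0\to\prod_{i\in I}Q_i$ has virtually polycyclic kernel and image of finite index, then $\Gamma$ is of type $\Fu$.
\end{lemma}

\begin{proof}
In each orbit $J$, choose a point $j$ and elements $t_i$ with $t_ij=i$ for $i\in J$. Sending $\gamma$ to its permutation of $J$, together with the classes of the elements $t_{\gamma i}^{-1}\gamma t_i$, defines a homomorphism $\Gamma\to Q_j\wr\Sym(J)$. Take the product of these over all orbits. When $Q_i$ is identified with $Q_j$ by means of $t_i$, the restriction of this product to $\Gamma^0$ is the given homomorphism. So the product has virtually polycyclic kernel and image of finite index. Now apply lemma~\ref{closure}(ii) and proposition~\ref{seifert}.
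\end{proof}

Two families of examples will serve as our base spaces.

\begin{lemma}\label{base}
The groups $\GL(k,\Z)$ are of type $\Fu$. So is the extended mapping class group $\Mod^{\pm}(S)$ of a connected orientable surface $S$ of finite type with $\chi(S)<0$.
\end{lemma}

\begin{proof}
The symmetric space of $\GL(k,\mathbf R)$ is a model for $\Eu\GL(k,\Z)$, and it retracts equivariantly to the cocompact complex of well-rounded forms \cite{Ash}.

For surfaces we recall the idea of \cite{JW}, in order to include orientation-reversing classes. The group $\Mod^\pm(S)$ acts smoothly and properly on Teichm\"uller space, and its finite subgroups have contractible fixed sets \cite{Ker,Wol}. Choose $\epsilon>0$ so that distinct simple closed geodesics shorter than $\epsilon$ are always disjoint. Let $\lambda\colon(0,\infty)\to[0,\infty)$ be a smooth function that vanishes on $[\epsilon,\infty)$, has negative derivative on $(0,\epsilon)$, and tends to infinity at $0$. Put $f=\sum_c\lambda(\ell_c)$, where $\ell_c$ runs through the length functions of the simple closed geodesics. The sum is locally finite, so $f$ is smooth and invariant.

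The lengths of the curves shorter than $\epsilon$ are part of a system of Fenchel--Nielsen coordinates. Hence $df\ne0$ wherever $f>0$. By Mumford's compactness theorem, the sublevel sets of $f$ are cocompact. The gradient flow of an invariant Riemannian metric therefore gives an equivariant deformation retraction onto $\{f\le1\}$. This smooth cocompact manifold with boundary has an equivariant triangulation \cite{Ill}.
\end{proof}

\section{Fuchsian and virtually abelian groups}\label{vertex}

We examine the two kinds of vertex groups in theorem~\ref{GL}(c) that can have infinite $M_v$.

\begin{proposition}\label{fuchsian}
If $H$ is Fuchsian, then $\Mod(H)$ is of type $\Fu$. The classes that restrict on each boundary subgroup to conjugation by an element of $H$ form a subgroup of finite index in $\Mod(H)$.
\end{proposition}

\begin{proof}
Write $\Lambda=H/F$ for the orbifold group. It is a nonelementary discrete group of isometries of the hyperbolic plane, so it has no nontrivial finite normal subgroup. Thus $F$ is characteristic, and there is a homomorphism $\Out(H)\to\Out(\Lambda)$.

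Its kernel is finite, because an automorphism inducing the identity on $\Lambda$ has at most $|F|$ possible values on each of finitely many generators. Its image has finite index. Indeed, given a finite presentation of $\Lambda$, an extension of $\Lambda$ with kernel $F$ is determined by the actions on $F$ of lifts of the generators and by the values in $F$ of the relators. So there are finitely many such extensions up to isomorphism over $\Lambda$. The group $\Aut(\Lambda)$ permutes them, and the automorphisms that fix the class of $H$ lift to $H$. Since $\Mod(H)$ is the full preimage of $\Mod(\Lambda)$, proposition~\ref{seifert} reduces the first assertion to the case $H=\Lambda$.

Choose a characteristic subgroup $\Lambda_0$ of finite index in $\Lambda$ that is torsionfree and orientation-preserving. Then $\Lambda_0=\pi_1(S)$ for an orientable surface $S$, and $\Mod(\Lambda_0)=\Mod^\pm(S)$ by the Dehn--Nielsen--Baer theorem \cite[chapter~8]{FM}. The centralizer of $\Lambda_0$ in $\Lambda$ is trivial. Hence $\Lambda$ imbeds in $\Aut(\Lambda_0)$, and restriction identifies $\Aut(\Lambda)$ with its normalizer there. The boundary subgroups of $\Lambda_0$ are the intersections of $\Lambda_0$ with those of $\Lambda$, and each of the latter is the unique maximal two-ended subgroup containing its intersection. Consequently
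$$\Mod(\Lambda)\cong N(K)/K,\qquad K=\Lambda/\Lambda_0\subset\Mod^\pm(S),$$
where the normalizer is taken in $\Mod^\pm(S)$. Lemmas~\ref{base} and~\ref{closure}(iii) give the first assertion.

For the second, a finite-index subgroup of $\Mod(H)$ preserves the conjugacy class of each boundary subgroup $B$. Since $B$ is its own normalizer, this subgroup maps to $\Out(B)$, which is finite because $B$ is two-ended. Intersect the kernels, over the finitely many conjugacy classes of $B$.
\end{proof}

\begin{proposition}\label{abelian}
Let $P$ be a finitely generated virtually abelian group, and let $\cE$ be a union of finitely many conjugacy classes of subgroups of $P$. Let $M\subset\Out(P)$ consist of the classes that restrict on each member of $\cE$ to conjugation by an element of $P$. If a subgroup $Q\subset\Out(P)$ preserves $\cE$ and contains $M$ with finite index, then $Q$ is of type $\Fu$. In particular, $\Out(P)$ is of type $\Fu$.
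\end{proposition}

\begin{proof}
Let $L$ be a characteristic free abelian subgroup of finite index $m$ in $P$, written additively, and let $F$ be the finite image of $P$ in $\GL(L)$. Let $U$ consist of the elements of $L$ that have a positive multiple in the subgroup generated by the groups $E\cap L$, $E\in\cE$. Then $\bar L=L/U$ is free abelian, and $P[Q]$ acts on it, normalizing the image $\bar F$ of $F$. We obtain a homomorphism
$$\pi\colon Q\to N_{\GL(\bar L)}(\bar F)/\bar F.$$
The target is of type $\Fu$, by lemmas~\ref{base} and~\ref{closure}(iii). We check the hypotheses of proposition~\ref{seifert}.

There are only finitely many subgroups $E\cap L$, and on each of them an element of $P[M]$ agrees with an element of $F$. So $P[M]$, and hence $P[Q]$, acts on $U$ through a finite group. The preimage of $\ker\pi$ in $\Aut(P)$ therefore has a subgroup of finite index acting trivially on $U$, on $\bar L$, and on $P/L$. Restriction to $L$ maps this subgroup into $\Hom(\bar L,U)$, with kernel contained in the group of crossed homomorphisms $P/L\to L$. Both are finitely generated abelian, so $\ker\pi$ is virtually polycyclic.

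To study the image, let $q\colon L\to\bar L$ be the projection. Choose an $F$-equivariant section $s\colon\bar L\otimes\Q\to L\otimes\Q$ of $q$, and an integer $k>0$ with $ks(\bar L)\subset L$. Let $c\in\GL(\bar L)$ centralize $\bar F$ and be congruent to the identity modulo $km^2$. Such elements form a subgroup of finite index in the normalizer of $\bar F$, so it suffices to realize $c$ by an element of $P[M]$. Put
$$\theta=m^{-2}\,s(c-1)q.$$
This is an $F$-equivariant endomorphism of $L$ that vanishes on $U$. The map $1+m^2\theta$ is the identity on $U$ and induces $c$ on $\bar L$, so it is an automorphism of $L$.

Since $m$ annihilates $H^2(P/L;L)$, the inflation-restriction sequence provides a crossed homomorphism $\tau\colon P\to L$ with $\tau(x)=mx$ for $x\in L$. Then $\delta=m\theta\tau$ is also a crossed homomorphism, and $\alpha(p)=\delta(p)p$ is an endomorphism of $P$. It restricts to $1+m^2\theta$ on $L$ and induces the identity on $P/L$, so it is an automorphism inducing $c$. For $E\in\cE$, the crossed homomorphism $\theta\tau$ vanishes on $E\cap L$. Its restriction to $E$ thus factors through $E/(E\cap L)$, whose order divides $m$. Hence $\delta|_E$ is principal, which means that $\alpha|_E$ is conjugation by an element of $L$. So $\alpha\in P[M]$, as required.

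The last assertion is the case when $\cE$ is empty.
\end{proof}

\section{One-ended groups}\label{oneend}

\begin{theorem}\label{oneended}
If $G\in\cC$ is one-ended, then $\Out(G)$ is of type $\Fu$.
\end{theorem}

\begin{proof}
By proposition~\ref{abelian} we may assume that $G$ is not virtually abelian. Let $\Gamma=\Out(G)$, and let $T$ be the tree of theorem~\ref{GL}. For each vertex $v$ put $Q_v=\rho_v(\Gamma_v)$. Since $\Gamma^0$ has finite index in $\Gamma_v$, part (b) of that theorem shows that $Q_v$ contains $M_v$ with finite index.

We claim that $Q_v$ is of type $\Fu$, and consider the three cases of part (c). If $M_v$ is finite, then so is $Q_v$. If $G_v$ is virtually abelian, apply proposition~\ref{abelian} to the family of incident edge groups, which is preserved by $Q_v$. Suppose finally that $G_v$ is Fuchsian. Its boundary subgroups are exactly the maximal two-ended subgroups that contain an incident edge group, so $Q_v\subset\Mod(G_v)$. Every incident edge group lies in a boundary subgroup, so $M_v$ contains the finite-index subgroup of $\Mod(G_v)$ described in proposition~\ref{fuchsian}. Thus $Q_v$ has finite index in $\Mod(G_v)$, and the claim follows from that proposition.

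Let $I$ be the vertex set of $T/G$, and take $N_v=\ker\rho_v$. These subgroups are permuted by conjugation. By (a) and (b), the homomorphism $\Gamma^0\to\prod Q_v$ has finitely generated virtually abelian kernel and image of finite index. Lemma~\ref{permute} completes the proof.
\end{proof}

\section{Groups with infinitely many ends}\label{ends}

Until theorem~\ref{main}, $G$ denotes any finitely presented group with infinitely many ends. Call a $G$-tree \emph{terminal} if it has no proper invariant subtree, its vertices have valence at least three, its edge stabilizers are finite, and its vertex stabilizers are finite or one-ended. Inversions are allowed. Dunwoody's accessibility theorem \cite{Dun} provides such a tree, once we pass to the minimal subtree and erase the vertices of valence two. Every terminal tree has finite quotient.

A finite or one-ended group fixes a point in any tree on which it acts with finite edge stabilizers. So all terminal trees have the same elliptic subgroups. An infinite elliptic subgroup fixes only one vertex, so all terminal trees also have the same infinite vertex stabilizers. We call these the \emph{one-ended factors} of $G$.

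Let $\cP(G)$ be the set of equivariant isomorphism classes of terminal trees. Write $T'\le T$ when $T'$ results from collapsing an invariant set of edges of $T$. The group $\Out(G)$ acts on this partially ordered set by changing the action, and hence on its order complex $X(G)$.

\begin{theorem}[Guirardel and Levitt]\label{contractible}
$X(G)$ is contractible.
\end{theorem}

\noindent The terminal trees with invariant metrics form a deformation space, restricted to finite edge groups. It is contractible in the weak topology by \cite[theorem~6.1]{GLdef}; see also \cite{Clay}. Its projectivization is a simplicial complex with some faces missing, whose open simplices are indexed by $\cP(G)$, and it deformation retracts to its spine $X(G)$.

\begin{lemma}\label{unique}
There is at most one equivariant collapse map $f\colon T\to T'$ between two terminal trees. In particular, the only equivariant automorphism of a terminal tree is the identity.
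\end{lemma}

\begin{proof}
Let $v$ be a vertex of $T$. By minimality, every edge lies on the axis of a hyperbolic element. So there are hyperbolic elements $g_1,g_2,g_3$ whose attracting ends lie in three different directions at $v$. They are also hyperbolic in $T'$, and $f$ carries the ray from $v$ to the attracting end of $g_i$ onto the ray from $f(v)$ to its attracting end in $T'$. No two of these image rays share an edge. Thus $f(v)$ is the center of the tripod spanned by the three ends in $T'$, which does not depend on $f$.
\end{proof}

It follows that $Z(G)$ acts trivially on every terminal tree, and so is finite. Also, if $\Gamma\subset\Out(G)$ fixes $T\in\cP(G)$, then each $\alpha\in G[\Gamma]$ is induced by a unique $\alpha$-equivariant automorphism of $T$. This defines an action of $G[\Gamma]$ on $T$ of the kind considered in section~\ref{jsj}.

To study fixed sets we pass to finite extensions of $G$, an idea used in \cite{KV}, \cite{GLdef} and \cite{HK}.

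\begin{lemma}\label{fixed}
If $K\subset\Out(G)$ is finite, then $X(G)^K$ is contractible.
\end{lemma}

\begin{proof}
The group $G[K]$ contains $G/Z(G)$ as a normal subgroup of finite index. So it is finitely presented and has infinitely many ends. Minimality of a tree, and the property of being finite or one-ended, are unchanged on passing between $G$, $G/Z(G)$ and $G[K]$. A terminal $G[K]$-tree therefore restricts to a terminal $G$-tree fixed by $K$. Conversely, the action on a terminal $G$-tree fixed by $K$ extends uniquely to $G[K]$, and the extension is terminal. This gives an order-preserving bijection $\cP(G[K])\to\cP(G)^K$.

Its inverse also preserves order. For if $f\colon T\to T'$ is a $G$-equivariant collapse between trees fixed by $K$, and $\alpha\in G[K]$, then $\alpha^{-1}f\alpha$ is another one, and it equals $f$ by lemma~\ref{unique}. Hence $X(G)^K\cong X(G[K])$, which is contractible by theorem~\ref{contractible}.
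\end{proof}

We now impose conditions on the factors. Call a group $H$ \emph{suitable} if
\begin{enumerate}
\item[(S1)] $H$ is of type $\Fu$ and $Z(H)$ is finitely generated,
\item[(S2)] $\Out(H)$ is of type $\Fu$, and
\item[(S3)] $H[K]$ is of type $\Fu$ for every finite subgroup $K$ of $\Out(H)$.
\end{enumerate}

\begin{lemma}\label{cocompact}
If the one-ended factors of $G$ are suitable, then $X(G)/\Out(G)$ is compact.
\end{lemma}

\begin{proof}
Lemma~\ref{combination}, applied to a subdivided terminal tree, shows that $G$ is of type $\Fu$. Let $b$ bound the orders of its finite subgroups. For a group of type $\Fu$, let $\chi$ be the sum of $(-1)^{\dim\sigma}/|\mathrm{Stab}(\sigma)|$ over the orbits of cells of a cocompact model. This is the $L^2$-Euler characteristic, so it does not depend on the model \cite{LuckL2}. For a terminal tree $T$, the model built in lemma~\ref{combination} gives
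$$\chi(G)=\sum_v\chi(G_v)-\frac12\sum_\varepsilon\frac1{|G_\varepsilon|},$$
where $v$ and $\varepsilon$ run through the orbits of vertices and of oriented edges. The infinite vertex groups do not depend on $T$, so neither does
$$c=\frac12\sum_\varepsilon\frac1{|G_\varepsilon|}-\sum_{G_v\text{ finite}}\frac1{|G_v|}.$$
When $G_v$ is finite, the sum of $1/|G_\varepsilon|$ over the orbits of edges leaving $v$ is the valence of $v$ divided by $|G_v|$, which is at least $3/|G_v|$. Hence $c\ge\frac16\sum_\varepsilon 1/|G_\varepsilon|$, and $T$ has at most $6bc$ orbits of oriented edges.

The quotient graph of groups of the barycentric subdivision of $T$ therefore has bounded size. Its vertex and edge groups lie in finitely many isomorphism classes. By (S1), there are finitely many possibilities for each edge monomorphism, up to conjugation in the vertex group. So only finitely many graphs of groups occur, up to isomorphism. Trees with isomorphic graphs of groups differ by an automorphism of $G$, so $\cP(G)/\Out(G)$ is finite. Since each tree has finitely many collapses, there are finitely many orbits of chains as well.
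\end{proof}

To analyze the stabilizer of a tree, we record each vertex group together with its action on the incident edges. Let $H$ act on a set $E$ with finite stabilizers and finitely many orbits. Let $A(H,E)$ be the group of pairs $(\alpha,h)\in\Aut(H)\times\Sym(E)$ such that $h(g\varepsilon)=\alpha(g)h(\varepsilon)$ for all $g\in H$ and $\varepsilon\in E$. Each element of $H$ defines such a pair, by conjugation and translation. These pairs form a normal subgroup, and we write $O(H,E)$ for the quotient.

\begin{proposition}\label{star}
If $H$ is suitable, then $O(H,E)$ is of type $\Fu$.
\end{proposition}

\begin{proof}
Let $\varepsilon_1,\dots,\varepsilon_n$ represent the orbits in $E$, with stabilizers $C_1,\dots,C_n$. If $\alpha\in\Aut(H)$ satisfies $\alpha(C_i)=g_iC_ig_i^{-1}$ for all $i$, then $h(g\varepsilon_i)=\alpha(g)g_i\varepsilon_i$ defines a pair $(\alpha,h)$. Since $H$ has finitely many conjugacy classes of finite subgroups, the image of $O(H,E)\to\Out(H)$ has finite index. By (S2) and proposition~\ref{seifert}, it suffices to show that the preimage $O_K$ of a finite subgroup $K\subset\Out(H)$ is of type $\Fu$.

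By (S3), there is a cocompact simplicial model $R$ for $\Eu H[K]$. The group $H$ acts on $R$ through its inner automorphisms. Let $Y$ be the space of $H$-equivariant maps from $E$ to $R$. Evaluation at the $\varepsilon_i$ identifies it with a product of simplicial complexes,
$$Y=R^{C_1}\times\dots\times R^{C_n}.$$
A pair $(\alpha,h)$ with $\alpha\in H[K]$ acts on $Y$ by $f\mapsto\alpha\circ f\circ h^{-1}$, and the pairs coming from $H$ act trivially. So $O_K$ acts on $Y$, permuting the product cells. After barycentric subdivision, $Y$ is an $O_K$-CW complex. We verify the hypotheses of lemma~\ref{combination}.

Let $L\subset O_K$ be finite. Its preimage $\widetilde L$ in $A(H,E)$ contains the image of $H$ with finite index, so it acts on $E$ with finite stabilizers. The fixed set $Y^L$ is the space of $\widetilde L$-equivariant maps from $E$ to $R$. This is a finite product of fixed sets of finite subgroups of $H[K]$, so it is contractible.

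Next let $Z=\prod Z_H(C_i)$ be the product of the centralizers. For $z=(z_i)\in Z$, define $h_z(g\varepsilon_i)=gz_i^{-1}\varepsilon_i$. Then $z\mapsto(1,h_z)$ induces a homomorphism $Z\to O_K$. Its image has finite index. Indeed, every element in the kernel of $O_K\to K$ is represented by a pair $(1,h)$, the group of equivariant permutations $h$ contains $\prod N_H(C_i)/C_i$ with finite index, and $Z_H(C_i)$ has finite index in $N_H(C_i)$. The resulting action of $Z$ on $Y$ is the product of the actions of the groups $Z_H(C_i)$ on the complexes $R^{C_i}$.

Each of these actions is cocompact. To see this, let $\bar C_i$ be the image of $C_i$ in $\Inn(H)$. By lemma~\ref{closure}(iii), the normalizer of $\bar C_i$ in $H[K]$ acts cocompactly on $R^{C_i}$, and so does its finite-index subgroup lying in $\Inn(H)$. The preimage of that subgroup in $H$ is the normalizer of $C_iZ(H)$. The group $C_iZ(H)$ is finitely generated and its center has finite index, so its elements of finite order form a finite characteristic subgroup containing $C_i$. A subgroup of finite index in its normalizer therefore centralizes $C_i$. This proves that $Z$, and hence $O_K$, acts cocompactly on $Y$.

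Finally, the stabilizer in $Z_H(C_i)$ of a cell of $R$ maps to a finite subgroup of $H[K]$, with kernel $Z(H)$. So the cell stabilizers for $Z$, and therefore those for $O_K$, are finitely generated and virtually abelian. They are of type $\Fu$, and lemma~\ref{combination} applies.
\end{proof}

The automorphisms of graphs of groups used in the next proof are those of Bass and Jiang \cite{BJ} and Levitt \cite{Lev}.

\begin{proposition}\label{stabilizer}
If the one-ended factors of $G$ are suitable, then the stabilizer $\Gamma$ in $\Out(G)$ of any terminal tree is of type $\Fu$.
\end{proposition}

\begin{proof}
Let $T$ be the barycentric subdivision of the tree. For a vertex $v$, let $E_v$ be the set of edges at $v$, and put $O_v=O(G_v,E_v)$. If $G_v$ is finite then so are $E_v$ and $O_v$. Otherwise $O_v$ is of type $\Fu$ by proposition~\ref{star}. A representative fixing $v$ acts on $G_v$ and on $E_v$, and this defines a homomorphism $\Gamma_v\to O_v$. The kernels of these homomorphisms are permuted by conjugation. We will show that
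$$\Psi\colon\Gamma^0\to\prod O_v$$
has finite kernel and image of finite index. The image of $\Gamma_v$ then has finite index in $O_v$, so it is of type $\Fu$, and lemma~\ref{permute} applies to the action of $\Gamma$ on the vertices of $T/G$.

Let $\phi\in\Aut(G)$ represent an element of $\ker\Psi$. For every vertex $v$ of $T$, there is an element $a_v\in G$ that agrees with $\phi$ on $v$ and on $E_v$. Fix an edge $\varepsilon$ with an endpoint $v_0$, and change $\phi$ by an inner automorphism so that $a_{v_0}=1$. If $v$ and $w$ are adjacent, then $a_v^{-1}a_w$ fixes the edge joining them. Edge stabilizers are finite, so by induction on the distance from $v_0$, each $a_v$ lies in a finite set independent of $\phi$. For $s\in G$ we have
$$\phi(s)\,\varepsilon=\phi\cdot(s\varepsilon)=a_{sv_0}s\,\varepsilon,$$
so that $\phi(s)\in a_{sv_0}sG_\varepsilon$. Letting $s$ run through a finite generating set, we find only finitely many possibilities for $\phi$. Thus $\ker\Psi$ is finite.

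For the image, we use the quotient graph of groups. For an oriented edge $e$ with origin $v$, let $i_e\colon G_e\to G_v$ be the edge monomorphism. Then $E_v$ is the disjoint union of the coset spaces $G_v/i_e(G_e)$. Consider the pairs $(\alpha,h)\in A(G_v,E_v)$ for which there are elements $g_e\in G_v$ satisfying
\begin{equation}\label{pair}
\alpha(i_e(x))=g_e\,i_e(x)\,g_e^{-1},\qquad h\bigl(g\,i_e(G_e)\bigr)=\alpha(g)\,g_e\,i_e(G_e)
\end{equation}
for all edges $e$ leaving $v$, all $x\in G_e$ and all $g\in G_v$. These pairs form a subgroup of finite index. Indeed, a subgroup of finite index preserves each orbit in $E_v$. It maps to the finite group $\prod_e\Out(G_e)$ by correcting $\alpha$ so that it fixes the coset $i_e(G_e)$, and the kernel consists of pairs satisfying (\ref{pair}).

Choose such a pair $(\alpha_v,h_v)$ at every vertex. The path group of the graph of groups is generated by the vertex groups and the oriented edges, with the relations $\bar e=e^{-1}$ and $e\,i_{\bar e}(x)\,e^{-1}=i_e(x)$. By (\ref{pair}), these relations are preserved by
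$$\Phi(g)=\alpha_v(g)\quad(g\in G_v),\qquad\Phi(e)=g_e\,e\,g_{\bar e}^{-1}.$$
So $\Phi$ is an automorphism of the path group, its inverse being given by the inverse pairs. It restricts to an automorphism of $G$, and it acts on the Bass--Serre tree $T$, inducing the identity on $T/G$. For a path $\gamma$ from the base vertex to $v$, the neighbors of the vertex $\gamma G_v$ are the cosets of the paths $\gamma g e$. The automorphism $\Phi$ sends such a coset to that of $\Phi(\gamma)\alpha_v(g)g_e\,e$. After correcting by $\gamma\Phi(\gamma)^{-1}\in G$, it therefore induces the pair $(\alpha_v,h_v)$. Hence the image of $\Psi$ has finite index.
\end{proof}

\begin{theorem}\label{reduction}
Let $G$ be a finitely presented group with infinitely many ends. If its one-ended factors are suitable, then $\Out(G)$ is of type $\Fu$.
\end{theorem}

\begin{proof}
We apply lemma~\ref{combination} to $X(G)$. The action is cocompact by lemma~\ref{cocompact}, and finite subgroups have contractible fixed sets by lemma~\ref{fixed}. The stabilizer of a simplex $T_0<\dots<T_k$ has finite index in the stabilizer of $T_k$, because $T_k$ has only finitely many collapses. So it is of type $\Fu$, by proposition~\ref{stabilizer}.
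\end{proof}

\begin{theorem}[Main Theorem]\label{main}
Let $G$ be hyperbolic relative to a finite family of finitely generated virtually abelian subgroups. Then $\Out(G)$ and $\Aut(G)$ are of type $\Fu$.
\end{theorem}

\begin{proof}
If $G$ is finite or two-ended, then $\Out(G)$ is finite. If $G$ is one-ended, theorem~\ref{oneended} applies. Together with proposition~\ref{classC} and lemma~\ref{closure}(i), that theorem shows that every one-ended group in $\cC$ is suitable. If $G$ has infinitely many ends, its one-ended factors lie in $\cC$ by proposition~\ref{classC}(iv), so theorem~\ref{reduction} applies. Thus $\Out(G)$ is of type $\Fu$ in every case.

The preimage in $\Aut(G)$ of a finite subgroup of $\Out(G)$ lies in $\cC$, so $\Aut(G)$ is of type $\Fu$ by proposition~\ref{seifert}.
\end{proof}

\begin{corollary}\label{hyperbolic}
Let $G$ be a hyperbolic group, possibly with torsion. Then $\Out(G)$ and $\Aut(G)$ are of type $\Fu$.
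\end{corollary}

\begin{corollary}\label{consequences}
Let $G$ be as in theorem~\ref{main}. Then $\Out(G)$ has finitely many conjugacy classes of finite subgroups, and their normalizers and centralizers are of type $\Fu$. Every torsionfree subgroup of finite index in $\Out(G)$ is geometrically finite. Such subgroups exist if $G$ is one-ended or residually finite.
\end{corollary}

\begin{proof}
The assertions about finite subgroups follow from lemma~\ref{closure} and the remarks that open section~\ref{typeF}. A torsionfree subgroup of finite index acts freely and cocompactly on a cocompact model. If $G$ is one-ended or residually finite, then $\Out(G)$ is residually finite, by \cite{LM} and \cite{MO}. Some normal subgroup of finite index then avoids the finitely many conjugacy classes of nontrivial elements of finite order.
\end{proof}

The last assertion fails without a hypothesis on $G$. By \cite{OAI} there is a hyperbolic group that is not residually finite, so by \cite{KW} there is a hyperbolic group $H$ that is not virtually torsionfree. Put $G=H*\langle t\rangle$. The automorphisms that fix $H$ and send $t$ to $th$, for $h\in H$, form a copy of $H$ containing no nontrivial inner automorphism. Hence $\Out(G)$ has no geometrically finite subgroup of finite index, although it is of type $\Fu$. None of our proofs depends on this example.

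\section{Closed 3-manifolds}

In this section we use the Geometrization Theorem freely. We first check that the relevant factors satisfy the hypothesis of theorem~\ref{reduction}.

\begin{lemma}\label{aspherical}
The fundamental group $\pi$ of a closed orientable aspherical 3-manifold $N$ is suitable.
\end{lemma}

\begin{proof}
The manifold $N$ is a finite model for $\Eu\pi$, and $Z(\pi)$ is free abelian of rank at most three. This gives (S1).

For (S3), let $K\subset\Out(\pi)$ be finite. If $\pi$ is hyperbolic or virtually polycyclic, then so is $\pi[K]$. If $N$ is Seifert fibered over a hyperbolic orbifold, the fiber subgroup is characteristic. Then $\pi[K]$ has a cyclic normal subgroup with hyperbolic quotient, and proposition~\ref{seifert} applies. In the remaining case $N$ has a nontrivial torus decomposition and $Z(\pi)=1$. By the uniqueness of this decomposition and Waldhausen's theorem \cite{Wald}, the action of $\pi$ on the dual tree extends to $\pi[K]$. Each stabilizer in the subdivided tree has a normal subgroup of finite index that is the fundamental group of a torus, a Klein bottle, a hyperbolic manifold of finite volume, or a Seifert piece with hyperbolic base. In the first three cases the stabilizer lies in $\cC$. In the last it again has a cyclic normal subgroup with hyperbolic quotient. So lemma~\ref{combination} applies.

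It remains to prove (S2). If $N$ is not Haken, it is hyperbolic or Seifert fibered over a sphere with three cone points, and $\Out(\pi)$ is finite; see \cite{HM2}. If $N$ is Haken, then $\Out(\pi)=\cH(N)$ by \cite{Wald}, and we use the description in \cite{HM}. For the exceptional Seifert manifolds and the Sol torus bundles, $\cH(N)$ is either $\GL(3,\Z)$ or finitely generated and virtually free, possibly finite \cite[section~5 and the proof of theorem~7.7]{HM}. These groups are of type $\Fu$.

In all other cases there is a homomorphism from $\cH(N)$ to the product of a finite group and the mapping class group of a surface $B$ of finite type, possibly disconnected. It has finitely generated virtually abelian kernel and image of finite index. This is \cite[6.2--6.4]{HM} when $N$ is Seifert fibered, and \cite[7.1--7.6]{HM} otherwise; the $I$-bundle factor that appears there is absent because $N$ is closed. The mapping class group of $B$ has finite index in a product of wreath products of mapping class groups of connected surfaces. Each of those is finite, or $\GL(2,\Z)$, or $\Mod(\Lambda)$ for a Fuchsian group $\Lambda$. By propositions~\ref{fuchsian} and~\ref{seifert} and lemmas~\ref{closure} and~\ref{base}, $\cH(N)$ is of type $\Fu$.
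\end{proof}

\begin{theorem}\label{threemanifolds}
For every closed connected orientable 3-manifold $M$, the mapping class group $\cH(M)$ is of type $\Fu$.
\end{theorem}

\begin{proof}
The homomorphism $\cH(M)\to\Out(\pi_1(M))$ has finite kernel and image of finite index \cite{McC,HM2}. By proposition~\ref{seifert}, it is enough to show that $\Out(\pi_1(M))$ is of type $\Fu$. This group is finite if $\pi_1(M)$ is finite or two-ended. If $\pi_1(M)$ has one end, then $M$ is aspherical and lemma~\ref{aspherical} applies. Otherwise, the one-ended factors of $\pi_1(M)$ are the conjugates of the fundamental groups of the aspherical prime summands of $M$. They are suitable by lemma~\ref{aspherical}, and theorem~\ref{reduction} gives the result.
\end{proof}

\begin{thebibliography}{99}
{\footnotesize

\bibitem{Ash} A. Ash, Deformation retracts with lowest possible dimension of arithmetic quotients of self-adjoint homogeneous cones, {\em Math. Ann.} 225 (1977) 69--76; Small-dimensional classifying spaces for arithmetic subgroups of general linear groups, {\em Duke Math. J.} 51 (1984) 459--468.

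\bibitem{BJ} H. Bass and R. Jiang, Automorphism groups of tree actions and of graphs of groups, {\em J. Pure Appl. Algebra} 112 (1996) 109--155.

\bibitem{BDM} J. Behrstock, C. Dru\c{t}u and L. Mosher, Thick metric spaces, relative hyperbolicity, and quasi-isometric rigidity, {\em Math. Ann.} 344 (2009) 543--595.

\bibitem{Bow} B. Bowditch, Cut points and canonical splittings of hyperbolic groups, {\em Acta Math.} 180 (1998) 145--186.

\bibitem{BT} C. Bregman and B. Tshishiku, Sphere decomposition for finite subgroups of 3-manifold mapping class groups, arXiv:2610.31798.

\bibitem{Car} M. Carette, The automorphism group of accessible groups, {\em J. London Math. Soc.} 84 (2011) 731--748.

\bibitem{Clay} M. Clay, Contractibility of deformation spaces of $G$-trees, {\em Algebr. Geom. Topol.} 5 (2005) 1481--1503.

\bibitem{CV} M. Culler and K. Vogtmann, Moduli of graphs and automorphisms of free groups, {\em Invent. Math.} 84 (1986) 91--119.

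\bibitem{DS} C. Dru\c{t}u and M. Sapir, Tree-graded spaces and asymptotic cones of groups, {\em Topology} 44 (2005) 959--1058.

\bibitem{Dun} M. Dunwoody, The accessibility of finitely presented groups, {\em Invent. Math.} 81 (1985) 449--457.

\bibitem{FM} B. Farb and D. Margalit, {\em A Primer on Mapping Class Groups}, Princeton University Press (2012).

\bibitem{GLfree} V. Guirardel and G. Levitt, The outer space of a free product, {\em Proc. London Math. Soc.} 94 (2007) 695--714.

\bibitem{GLdef} V. Guirardel and G. Levitt, Deformation spaces of trees, {\em Groups Geom. Dyn.} 1 (2007) 135--181.

\bibitem{GLsplit} V. Guirardel and G. Levitt, Splittings and automorphisms of relatively hyperbolic groups, {\em Groups Geom. Dyn.} 9 (2015) 599--663.

\bibitem{GLMcCool} V. Guirardel and G. Levitt, McCool groups of toral relatively hyperbolic groups and stabilizers of automorphisms, {\em Algebr. Geom. Topol.} 15 (2015) 3485--3534.

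\bibitem{HaMa} E. Hadziosmanovic and G. Mangioni, Outer automorphism groups of hyperbolic groups, bounded extensions, and hierarchical hyperbolicity, arXiv:2605.23829.

\bibitem{HK} S. Hensel and D. Kielak, Nielsen realization by gluing: limit groups and free products, {\em Michigan Math. J.} 67 (2018) 199--223.

\bibitem{HM} S. Hong and D. McCullough, Ubiquity of geometric finiteness in mapping class groups of Haken 3-manifolds, {\em Pacific J. Math.} 188 (1999) 275--301. Statements are numbered as in the 1997 preprint.

\bibitem{HM2} S. Hong and D. McCullough, Mapping class groups of 3-manifolds, then and now, {\em Contemp. Math.} 597 (2013) 53--63.

\bibitem{Ill} S. Illman, Existence and uniqueness of equivariant triangulations of smooth proper $G$-manifolds with some applications to equivariant Whitehead torsion, {\em J. Reine Angew. Math.} 524 (2000) 129--183.

\bibitem{JW} L. Ji and S. Wolpert, A cofinite universal space for proper actions for mapping class groups, arXiv:0811.3871.

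\bibitem{KLR} Y. Kamishima, K. B. Lee and F. Raymond, The Seifert construction and its applications to infranilmanifolds, {\em Quart. J. Math.} 34 (1983) 433--452.

\bibitem{KW} I. Kapovich and D. Wise, The equivalence of some residual properties of word-hyperbolic groups, {\em J. Algebra} 223 (2000) 562--583.

\bibitem{Ker} S. Kerckhoff, The Nielsen realization problem, {\em Ann. of Math.} 117 (1983) 235--265.

\bibitem{KV} S. Krsti\'c and K. Vogtmann, Equivariant outer space and automorphisms of free-by-finite groups, {\em Comment. Math. Helv.} 68 (1993) 216--262.

\bibitem{LN} I. Leary and B. Nucinkis, Some groups of type $VF$, {\em Invent. Math.} 151 (2003) 135--165.

\bibitem{Lev} G. Levitt, Automorphisms of hyperbolic groups and graphs of groups, {\em Geom. Dedicata} 114 (2005) 49--70.

\bibitem{LM} G. Levitt and A. Minasyan, Residual properties of automorphism groups of (relatively) hyperbolic groups, {\em Geom. Topol.} 18 (2014) 2985--3023.

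\bibitem{Luck} W. L\"uck, The type of the classifying space for a family of subgroups, {\em J. Pure Appl. Algebra} 149 (2000) 177--203.

\bibitem{LuckL2} W. L\"uck, {\em $L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer-Verlag (2002).

\bibitem{LW} W. L\"uck and M. Weiermann, On the classifying space of the family of virtually cyclic subgroups, {\em Pure Appl. Math. Q.} 8 (2012) 497--555.

\bibitem{MPP} E. Mart\'{\i}nez-Pedroza and P. Przytycki, Dismantlable classifying space for the family of parabolic subgroups of a relatively hyperbolic group, {\em J. Inst. Math. Jussieu} 18 (2019) 329--345.

\bibitem{McC} D. McCullough, Topological and algebraic automorphisms of 3-manifolds, in {\em Groups of Self-Equivalences and Related Topics}, Lecture Notes in Mathematics 1425 (1990) 102--113.

\bibitem{MO} A. Minasyan and D. Osin, Normal automorphisms of relatively hyperbolic groups, {\em Trans. Amer. Math. Soc.} 362 (2010) 6079--6103.

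\bibitem{Mis} G. Mislin, Classifying spaces for proper actions of mapping class groups, arXiv:0905.0833.

\bibitem{OAI} OpenAI, A torsion-free hyperbolic group that is not residually finite, preprint (September 2026), github.com/openai/math.

\bibitem{Osin} D. Osin, Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems, {\em Mem. Amer. Math. Soc.} 843 (2006).

\bibitem{Sela} Z. Sela, Structure and rigidity in (Gromov) hyperbolic groups and discrete groups in rank 1 Lie groups II, {\em Geom. Funct. Anal.} 7 (1997) 561--593.

\bibitem{Wald} F. Waldhausen, On irreducible 3-manifolds which are sufficiently large, {\em Ann. of Math.} 87 (1968) 56--88.

\bibitem{Wol} S. Wolpert, Geodesic length functions and the Nielsen problem, {\em J. Differential Geom.} 25 (1987) 275--296.

}
\end{thebibliography}
\end{document}
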